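\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,paralist}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tri}{tri}
\DeclareMathOperator{\cro}{cr}

\begin{document}

\title{Asymptotic Sierksma theorems via weighted point selection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\small
Sierksma conjectured in 1979 that any $(r-1)(d+1)+1$ points in $\R^d$ have at least $((r-1)!)^d$ Tverberg partitions into $r$ parts. We prove this in the plane up to a factor $e^{o(r)}$, with no arithmetic condition on~$r$. For large $r$ we prove the planar conjecture itself for all sets in general position that admit a point of relative depth at least $\frac13+\varepsilon$. In every dimension we obtain the conjectured count up to a factor $e^{o(r)}$, even for continuous maps, once $o(r)$ further points are allowed. These results follow from a selection theorem in which the weights of the vertices depend continuously on the point to be selected.
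\end{abstract}

\section{Introduction}

A \emph{Tverberg partition} of a family of points in $\R^d$ is an unordered partition into $r$ parts whose convex hulls have a point in common. Any $(r-1)(d+1)+1$ points have one~\cite{Tverberg}. The configuration that is believed to have the fewest is colorful: Put $r-1$ points of color $i$ at the $i$th vertex of a $d$-simplex and one further point at its center. The Tverberg partitions then consist of the center and $r-1$ rainbow simplices, so there are $((r-1)!)^d$ of them. Sierksma~\cite{Sierksma} conjectured that no configuration has fewer.

The conjecture is easy for $d=1$ and for $r=2$. It also holds for $(d,r)=(2,3)$; see Hell~\cite{Hell3} and Sober\'on~\cite{Soberon}. Hell~\cite{Hell2} proved the lower bound $(r-d)!$, and M.~Blagojevi\'c and P.~Blagojevi\'c~\cite{BB} recently found bounds for arbitrary $r$ that grow with~$d$.

Colorful statements are often proved with theorems of Borsuk--Ulam type, and Frick and Wellner~\cite{FW} showed that these theorems have colorful versions themselves, for antipodal and for $\mathbb Z/p$-symmetry. Such results produce one transversal, whereas Sierksma's conjecture asks for a count. By equivariant methods Vu\v ci\'c and \v Zivaljevi\'c~\cite{VZ} found $(r/2)^{(r-1)(d+1)/2}/(r-1)!$ partitions for prime $r$, and Hell~\cite{Hell1} treated prime powers. For large $r$, this bound and the bound $(r-d)!$ for $d\ge2$ are at most about the square root of the conjectured number.

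This leads to the question: \emph{Does every point set have as many Tverberg partitions as a colored one?} We answer it up to subexponential factors in the plane, and with a little slack in every dimension.

\begin{thm}\label{thm:main}
~
\begin{compactenum}[(a)]
\item There is a constant $C$ such that for every $r\ge2$ any $3r-2$ points in $\R^2$ have at least
\[ \exp\big(-Cr^{12/13}\log r\big)\cdot((r-1)!)^2 \]
Tverberg partitions into $r$ parts.
\item Let $d\ge1$ and $\varepsilon>0$, let $r$ be sufficiently large, and let $m\ge(1+\varepsilon)(d+1)r$. For every continuous map $f\colon\Delta_{m-1}\to\R^d$ there are a point $x$ and at least $e^{-\varepsilon r}(r!)^d$ families $\{\sigma_1,\dots,\sigma_r\}$ of pairwise disjoint $d$-faces with $x\in f(\sigma_1)\cap\dots\cap f(\sigma_r)$.
\end{compactenum}
\end{thm}

By part~(a) and Sierksma's example, the minimum number of Tverberg partitions in the plane is $((r-1)!)^2e^{o(r)}$. In part~(b) some additional vertices are unavoidable in high dimensions, because the topological Tverberg theorem fails there when $r$ is not a prime power~\cite{MW,BFZ}. We do not prove Sierksma's conjecture in full: a subexponential factor remains in~(a), and for $d\ge3$ we need the additional vertices even for affine maps.

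The ingredients of Theorem~\ref{thm:main}, and one strengthening of it, are the following:
\begin{compactenum}[(i)]
\item Give the vertices weights that depend continuously on a point $x\in\R^d$. Then for some $x$, the simplices that cover $x$ (up to an arbitrarily small error) carry a fraction $(d+1)!/(d+1)^{d+1}$ of the weight at~$x$; see Theorem~\ref{thm:select}.
\item If the weights are chosen to be the dual variables of an entropy maximization problem, this gives a fractional Tverberg partition with as much entropy as in Sierksma's example; see Lemma~\ref{lem:frac}. We turn entropy into a count in Lemma~\ref{lem:count}.
\item In the plane Sierksma's conjecture holds for large $r$, with exponential room, unless the centerpoint theorem is nearly tight for the given set; see Theorem~\ref{thm:deep}.
\end{compactenum}

Theorem~\ref{thm:select} belongs to the line of selection theorems of Boros and F\"uredi~\cite{BF}, B\'ar\'any~\cite{Barany} and Gromov~\cite{Gromov}. These count single simplices through a point. That does not suffice here, since the simplices might all avoid some vertex, and the moving weights prevent this. Our proof combines a degree argument in the spirit of Gromov's with a dimension count familiar from Angehrn and Siu~\cite{AS}, and with the acyclicity of dual complexes, for which see also Payne~\cite{Payne}. The duality in (ii) is the one behind Gurvits's capacity~\cite{Gurvits}, and counting matchings by entropy follows Cuckler and Kahn~\cite{CK}. The proof of (iii) adapts the ray argument of Fox, Gromov, Lafforgue, Naor and Pach~\cite{FGLNP}.

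\section{Preliminaries}

Throughout, $n=d+1$, and implicit constants depend only on~$d$. The simplex $\Delta_{m-1}$ has vertex set $[m]$, and we identify a family of $m$ points with an affine map on it. For a continuous $f\colon\Delta_{m-1}\to\R^d$ and a tuple $\sigma=(i_1,\dots,i_n)\in[m]^n$, whose entries may repeat, $f(\sigma)$ is the image of the face spanned by the entries. For $v\in\R^m$ let $v_\sigma=v_{i_1}\cdots v_{i_n}$. Let $W_m$ be the set of probability vectors on $[m]$ with positive entries, and put
\[ Z_\rho(x,v)=\sum_{\sigma\in[m]^n:\ \dist(x,f(\sigma))\le\rho}v_\sigma . \]
A probability distribution $\pi$ on $[m]^n$ has \emph{uniform marginals} if each coordinate is uniformly distributed. Its \emph{entropy} is $\Ent(\pi)=-\sum_\sigma\pi(\sigma)\log\pi(\sigma)$. A \emph{matching} is a family of pairwise disjoint $n$-subsets. The \emph{depth} of a point in a planar set $X$ is the least number of points of $X$ in a closed halfplane containing it.

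\begin{lem}[Birch~\cite{Birch}]\label{lem:birch}
Let $X\subset\R^2$ have $3j$ points, and let $x$ be a point of depth at least $j$ that lies on no line through two of them. Then $X$ splits into $j$ triangles containing~$x$.
\end{lem}

Indeed, number the points in angular order around $x$ and take the triangles $\{i,i+j,i+2j\}$.

Given a partition of $[m]$, a \emph{box} is a product of $n$ parts, which are its \emph{sides}. Let $\cH\subseteq[m]^n$. The \emph{density} of a product set $t$ is $|\cH\cap t|/|t|$. A box is \emph{$\delta$-regular} if its density changes by at most $\delta$ whenever each side is replaced by a subset containing at least a $\delta$-fraction of it.

\begin{lem}[Weak regularity lemma~\cite{Chung}]\label{lem:reg}
For $\delta>0$ there is a $K=K(n,\delta)$ with the following property. If $\cH\subseteq[m]^n$ is the set of ordered edges of an $n$-uniform hypergraph, then $[m]$ has a partition into at most $K$ parts such that all but $\delta m^n$ tuples lie in $\delta$-regular boxes.
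\end{lem}

We refer to Lazarsfeld's book~\cite{Laz} for divisors and log resolutions. Let $D$ be a simple normal crossing (snc) divisor on a smooth complex projective variety~$Y$. Its \emph{dual complex} $\Delta(D)$ has a $j$-simplex for each connected component of each intersection of $j+1$ components of~$D$. We use two known facts. First, $H^i(Y,K_Y+\lceil P\rceil)=0$ for $i>0$ if $P$ is a nef and big $\Q$-divisor with snc support (Kawamata--Viehweg vanishing, \cite[Thm.~9.1.18]{Laz}). Second, $H^i(\Delta(D);\C)$ injects into $H^i(D,\cO_D)$; see~\cite[Lemma~3.63]{Kollar}.

\begin{lem}\label{lem:dual}
Let $Y$ be a smooth projective rational variety of dimension $n\ge2$. Let $P$ be an effective nef and big divisor on $Y$ with snc support~$D$. Then $\widetilde H_i(\Delta(D);\Q)=0$ for $i\le n-2$.
\end{lem}

\begin{proof}
For small rational $\varepsilon>0$ we have $\lceil\varepsilon P\rceil=D$. Vanishing and Serre duality give $H^i(Y,\cO_Y(-D))=0$ for $i<n$. Hence $H^i(D,\cO_D)\cong H^i(Y,\cO_Y)$ for $i\le n-2$. Since $Y$ is rational, this group is $\C$ for $i=0$ and zero otherwise. Now apply the second fact.
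\end{proof}

\section{Proof of the weighted selection theorem}

\begin{thm}\label{thm:select}
Let $f\colon\Delta_{m-1}\to\R^d$ and $v\colon\R^d\to W_m$ be continuous, and let $\rho>0$. Then there is an $x\in\R^d$ with $Z_\rho(x,v(x))\ge n!/n^n$.
\end{thm}

The idea is to represent vertices by hyperplanes in $\PP^n$, so that $d$-faces become points. If few faces cover $x$, then a polynomial of small degree vanishes to high order at all of them. Such polynomials give acyclic complexes that avoid these faces, and this contradicts a degree computation.

\begin{proof}
Let $\Omega$ be a closed ball around the origin whose interior contains the closed $\rho$-neighborhood of the image of~$f$. Suppose that the theorem fails. As $Z_\rho(x,v(x))$ is upper semicontinuous, there is a $\gamma\in(0,1)$ with $Z_\rho(x,v(x))\le\gamma^nn!/n^n$ on~$\Omega$. Fix $\gamma'\in(\gamma,1)$ and an integer $M$ with $(1-\gamma')M>nd^2$.

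\emph{Step 1: General position.}
Replace each vertex by $M$ copies. This gives a simplex with vertex set $I=[m]\times[M]$ that projects onto $\Delta_{m-1}$. In the rest of the proof, a \emph{face} is a nonempty subset of $I$ with at most $n$ elements, and it is \emph{small} if it has fewer than~$n$.

Let $g_0$ be a smooth map within $\rho/2$ of the composition of this projection with $f$. Put $g(y)=g_0(y)+\sum_iy_i\xi_i$ with $\xi_i\in\R^d$ of length less than $\rho/2$. The images of $d+1$ pairwise disjoint small faces can be translated independently by changing the $\xi_i$. The translations for which they meet form a null set, because $d+(d+1)(d-1)<d(d+1)$. So we may choose the $\xi_i$ such that no $d+1$ pairwise disjoint small faces have a common image point.

Say that a face $\tau$ \emph{covers} $x$ if $x\in g(\tau)$. By taking a maximal disjoint family, we find for each $x$ a set $U_x$ of at most $d^2$ vertices that meets all small faces covering~$x$. Let $u_i(x)\in(0,1]$ be the weight $v_j(x)$ of the vertex $j$ of which $i$ is a copy. Then $\sum_{i\in I}u_i(x)=M$. The set $S_x$ of $n$-element faces covering $x\in\Omega$ satisfies
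\begin{equation}\label{eq:few}
\sum_{\sigma\in S_x}\prod_{i\in\sigma}u_i(x)\le\frac{M^n}{n!}Z_\rho(x,v(x))\le\Big(\frac{\gamma M}{n}\Big)^n .
\end{equation}

\emph{Step 2: Polynomials.}
Choose linear forms $\ell_i$, $i\in I$, on $\C^{n+1}$ such that any $n+1$ of them are independent. Let $\Sigma$ be the set of nonzero vectors $w\in\R_{\ge0}^I$ whose support is a face, and write $|w|=\sum_iw_i$. For a nonzero homogeneous polynomial $F$, let $\nu_w(F)$ be the largest $c$ such that $F$ lies in the ideal generated by the products $\prod\ell_i^{\alpha_i}$, taken over the support of $w$, with $\sum\alpha_iw_i\ge c$. Then $\nu_w(FG)\ge\nu_w(F)+\nu_w(G)$. On the cone over a face $\tau$, expand $F$ in a basis containing the $\ell_i$ with $i\in\tau$. This shows that $\nu_w(F)$ is a minimum of finitely many linear functions of $w$ on that cone.

For a face $\tau$ let $w^\tau(x)\in\Sigma$ have entries $1/u_i(x)$ for $i\in\tau$ and zero elsewhere. We claim that for each $x\in\Omega$ there are an integer $s$ and a nonzero homogeneous $F$ with
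\begin{equation}\label{eq:F}
\deg F<s|I|\qquad\text{and}\qquad\nu_{w^\tau(x)}(F)>s\,|w^\tau(x)|\ \text{ for all faces $\tau$ covering $x$}.
\end{equation}
Let $s\to\infty$. For $\sigma\in S_x$, the requirement $\nu_{w^\sigma(x)}(F_0)>ns$ on a form $F_0$ of given degree imposes at most one linear condition for each $\alpha\in\mathbb Z_{\ge0}^\sigma$ with $\sum\alpha_i/u_i\le ns$. There are $(1+o(1))(ns)^n\prod_{i\in\sigma}u_i/n!$ such~$\alpha$. By~\eqref{eq:few} the total number of conditions is at most $(1+o(1))(\gamma Ms)^n/n!$. The forms of degree $\lfloor\gamma'Ms\rfloor$ make up a space of dimension $(1+o(1))(\gamma'Ms)^n/n!$, so some nonzero $F_0$ of this degree satisfies all conditions. Put
\[ F=F_0\cdot\prod_{i\in I}\ell_i^{\lceil s(1-u_i)\rceil}\cdot\prod_{i\in U_x}\ell_i^{\,ns+1}. \]
Its degree is at most $\gamma'Ms+s(|I|-M)+|I|+d^2(ns+1)$, which is less than $s|I|$ for large~$s$. Let $\tau$ cover $x$. The second factor contributes at least $s|w^\tau(x)|-s|\tau|$ to $\nu_{w^\tau(x)}(F)$. The first factor contributes more than $ns$ if $|\tau|=n$, and the third does so if $\tau$ is small. This proves~\eqref{eq:F}.

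A face that covers points arbitrarily close to $x$ also covers $x$. So the same $F$ and $s$ satisfy~\eqref{eq:F} on a neighborhood of~$x$. By compactness, and after passing to powers of the polynomials, we obtain one integer $s$, a triangulation of $\Omega$, and for each of its vertices $a$ a polynomial $F_a$ that satisfies~\eqref{eq:F} on the closed star of~$a$.

\emph{Step 3: Acyclic complexes.}
Let $L_i=\{\ell_i=0\}\subset\PP^n$ and $B=\sum_iL_i$. For a simplex $T$ of the triangulation, let $\mathfrak a_T$ be the ideal sheaf generated by $\prod_i\ell_i^s$ and the $F_a$ with $a\in T$. Let $\beta\colon Y\to\PP^n$ be a common log resolution of $B$ and all $\mathfrak a_T$. Write $\mathfrak a_T\cO_Y=\cO_Y(-E_T)$ and $P_T=s\beta^*B-E_T$.

The divisor $P_T$ is effective and supported on the snc divisor $\beta^{-1}(B)$. It is base point free, since $\mathfrak a_T$ is generated in degrees at most $s|I|$. It is big, since $\deg F_a<s|I|$ makes it linearly equivalent to $\beta^*\cO(1)$ plus an effective divisor. Let $\Delta^T\subseteq\Delta(\beta^{-1}(B))$ be the dual complex of the support of~$P_T$. By Lemma~\ref{lem:dual} it is $\Q$-acyclic through degree $d-1$. If $T\subseteq T'$, then $E_{T'}\le E_T$, and so $\Delta^T\subseteq\Delta^{T'}$.

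A point $y\in\Delta(\beta^{-1}(B))$ has barycentric coordinates $y_E$, indexed by components $E$. Define $w(y)$ by $w(y)_i=\sum_Ey_E\operatorname{ord}_E(\beta^*L_i)$. The hyperplanes $L_i$ with $w(y)_i>0$ all contain the image of the stratum belonging to $y$. So there are at most $n$ of them, and $y\mapsto w(y)$ is a continuous map to~$\Sigma$. We claim that
\begin{equation}\label{eq:avoid}
\text{for every $y\in\Delta^T$ there is a vertex $a\in T$ with }\ \nu_{w(y)}(F_a)<s\,|w(y)|.
\end{equation}
Let $\val$ be the monomial valuation with weights $y_E$ at the generic point of the stratum. We apply it to homogeneous polynomials after dividing by a power of a linear form that is a unit there. Then $\val(\ell_i)=w(y)_i$, and hence $\val(F)\ge\nu_{w(y)}(F)$ for all $F$. Every $E$ with $y_E>0$ has positive coefficient in $P_T$, so
\[ \val(\mathfrak a_T)=\sum_Ey_E\operatorname{ord}_E(E_T)<s\,|w(y)|=\val\Big(\prod_i\ell_i^s\Big). \]
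The minimum of $\val$ over the generators of $\mathfrak a_T$ is therefore attained at some $F_a$, and~\eqref{eq:avoid} follows.

\emph{Step 4: The degree argument.}
Let $x\in T$ and $y\in\Delta^T$. There is a unique expansion $w(y)=\sum_\tau c_\tau w^\tau(x)$ with $c_\tau\ge0$ in which the faces with $c_\tau>0$ form a chain. It is given by the level sets of the vector $(u_i(x)w(y)_i)_i$, and the $c_\tau$ are continuous in $(x,y)$. If all faces in this chain covered $x$, then~\eqref{eq:F} and concavity would give $\nu_{w(y)}(F_a)>s|w(y)|$ for all $a\in T$, contrary to~\eqref{eq:avoid}. So the numbers $c_\tau\dist(x,g(\tau))$ are not all zero. Let $z(x,y)$ be the average of the barycenters of the faces $\tau$ with these numbers as weights. It lies in the largest face of positive weight, and that face does not cover~$x$. Thus
\[ \Gamma(x,y)=\frac{x-g(z(x,y))}{\|x-g(z(x,y))\|} \]
is a continuous map from $\bigcup_TT\times\Delta^T$ to $S^{d-1}$.

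The spaces $T\times\Delta^T$ increase with $T$ and are $\Q$-acyclic through degree $d-1$. So there is an augmentation-preserving chain map $\Phi$ that sends each simplex $T$ to a rational singular chain in $T\times\Delta^T$. The cycle $\Phi(\partial\Omega)$ is a boundary, and so is its image under~$\Gamma$. On the other hand, this cycle lies over $\partial\Omega$, where $\Gamma$ is homotopic to $(x,y)\mapsto x/\|x\|$. Its projection to $\partial\Omega$ is homologous to the fundamental cycle, because the projection of $\Phi(T)$ lies in~$T$. Its image under $\Gamma$ is therefore nonzero in $\widetilde H_{d-1}(S^{d-1};\Q)$, a contradiction.
\end{proof}

We now choose the weights so that they penalize vertices that are used too often.

\begin{lem}\label{lem:frac}
Let $f\colon\Delta_{m-1}\to\R^d$ be continuous and let $\alpha,\kappa>0$. Suppose that for all small $\rho>0$ and all continuous $v\colon\R^d\to W_m$ there is an $x$ with
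\begin{equation}\label{eq:hyp}
Z_\rho(x,v(x))\ge\max\Big\{\alpha,\ \kappa m^n\prod_iv_i(x)^{n/m}\Big\}.
\end{equation}
Then there are a point $x$, a probability vector $v$ on $[m]$, and a distribution $\pi$ on $[m]^n$ with uniform marginals such that
\begin{compactenum}[(a)]
\item $\pi(\sigma)>0$ only if $x\in f(\sigma)$,
\item $\pi(\sigma)\le v_\sigma/\alpha$ for all $\sigma$,
\item $\Ent(\pi)\ge\log(\kappa m^n)$.
\end{compactenum}
\end{lem}

By Theorem~\ref{thm:select} and the inequality of arithmetic and geometric means, \eqref{eq:hyp} always holds with $\alpha=\kappa=n!/n^n$.

\begin{proof}
Let $\rho<\min\{\alpha,1\}$, and put $p_\sigma(x)=\max\{\rho,\min\{1,2-\dist(x,f(\sigma))/\rho\}\}$. For $\varphi\in\R^m$ define
\[ \Psi_x(\varphi)=\log\sum_\sigma p_\sigma(x)(e^\varphi)_\sigma-\frac nm\sum_i\varphi_i . \]
The strongly convex function $\Psi_x(\varphi)+\frac\rho2\|\varphi\|^2$ has a unique minimizer $\varphi(x)$, which is continuous in~$x$. Let $v(x)\in W_m$ be proportional to $e^{\varphi(x)}$, and choose $x$ as in~\eqref{eq:hyp}. Write $\varphi=\varphi(x)$ and $v=v(x)$, and put $Z=\sum_\sigma p_\sigma(x)v_\sigma\ge Z_\rho(x,v)$. The distribution $\pi(\sigma)=p_\sigma(x)v_\sigma/Z$ is symmetric and satisfies~(b).

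We have $\Psi_x(\varphi)=\log\big(Z/\prod_iv_i^{n/m}\big)\ge\log(\kappa m^n)$ and $\Psi_x(0)\le\log m^n$. Minimality gives $\frac\rho2\|\varphi\|^2\le\log(1/\kappa)$, so $\rho\|\varphi\|\to0$ as $\rho\to0$. The gradient vanishes at $\varphi$, which says that the common marginal $\pi_1$ of $\pi$ satisfies $n\pi_1(i)=n/m-\rho\varphi_i$. Since $p_\sigma\le1$,
\[ \Ent(\pi)\ge\log\sum_\sigma p_\sigma(x)(e^\varphi)_\sigma-\sum_in\pi_1(i)\varphi_i=\Psi_x(\varphi)+\rho\|\varphi\|^2\ge\log(\kappa m^n). \]
The point $x$ is within $\rho$ of the image of $f$. So along some sequence $\rho\to0$ the triple $(x,v,\pi)$ converges. The limit has uniform marginals and satisfies (b) and~(c). It satisfies (a) because $\pi(\sigma)\le p_\sigma(x)/\alpha$.
\end{proof}

\begin{rem}
By (a) and (c), at least $\kappa m^n$ tuples cover $x$. The examples of Bukh, Matou\v sek and Nivasch~\cite{BMN} thus show that the constant in Theorem~\ref{thm:select} cannot be increased.
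\end{rem}

\section{Counting disjoint faces with a common point}

We pass from a fractional partition to many matchings by a greedy choice inside boxes.

\begin{lem}\label{lem:count}
Let $k=m/n\ge1$ and $0<\eta\le1/e$. Let $\pi$ be a distribution on $[m]^n$ with uniform marginals and $\Ent(\pi)\ge\log(\kappa m^n)$. Let $\cH\subseteq[m]^n$ consist of tuples with distinct entries, and let $\cB$ be a set of boxes of a partition of~$[m]$. For $t\in\cB$ put $p_t=\pi(\cH\cap t)$ and $k_t=\lfloor(1-\eta)kp_t\rfloor$, and let $k'=\sum_tk_t$. Assume that
\begin{compactenum}[(a)]
\item $\sum_tp_t\ge1-\eta$,
\item if each side of a box $t\in\cB$ is replaced by a subset containing at least an $\eta$-fraction of it, then the density remains at least $1-\eta$ times that of~$t$.
\end{compactenum}
Then $k'\ge(1-2\eta)k-|\cB|$. The number of matchings that arise by choosing $k_t$ tuples from $\cH\cap t$ for each $t\in\cB$ is at least
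\[ \exp\Big(dk'\log\frac ke+k\log\frac{\kappa n^n}{n!}-O\big(\eta k\log\tfrac1\eta+|\cB|\log(ek)\big)\Big). \]
\end{lem}

\begin{proof}
The bound on $k'$ follows from~(a). We may discard boxes with $p_t=0$. Go through the boxes in a fixed order and choose the tuples one at a time from the unused vertices. Because the marginals are uniform, at most $(1-\eta)|V|$ vertices of any part $V$ are ever used, so (b) applies in every step. Let $q_t=|\cH\cap t|/m^n$. As $|V|(|V|-1)\cdots(|V|-j+1)\ge(|V|/e)^j$, the number of possible sequences of choices is at least $\prod_t\big((1-\eta)q_t(m/e)^n\big)^{k_t}$.

A matching arises from at most $n!^{k'}\prod_tk_t!$ sequences, and $k_t!\le ek\,(kp_t/e)^{k_t}$. The logarithm of the number of matchings is thus at least
\[ k'\Big(d\log\frac ke+\log\frac{n^n}{n!}+\log(1-\eta)\Big)-\sum_tk_t\log\frac{p_t}{q_t}-|\cB|\log(ek). \]
We have $\sum_\sigma\pi(\sigma)\log(m^n\pi(\sigma))\le\log(1/\kappa)$, and in particular $\kappa\le1$. Apply the log-sum inequality to each set $\cH\cap t$ and to the remaining tuples, which have mass at most~$\eta$. This gives
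\[ \sum_tp_t\log\frac{p_t}{q_t}\le\log\frac1\kappa+\eta\log\frac1\eta . \]
The rounding errors $\theta_t=(1-\eta)kp_t-k_t$ satisfy $0\le\theta_t\le\min\{1,kp_t\}$, so $\theta_t\log(q_t/p_t)\le\log(ek)$. Hence $\sum_tk_t\log(p_t/q_t)\le k\log\frac1\kappa+\eta k\log\frac1\eta+|\cB|\log(ek)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Fix $\eta>0$ small in terms of $d$ and $\varepsilon$. By restricting $f$ to a face we may assume that $m=\lceil(1+4\eta)nr\rceil$. Take $x$, $v$, $\pi$ from Lemma~\ref{lem:frac} with $\alpha=\kappa=n!/n^n$.

Any set $A$ of at most $\lambda m^n$ tuples has $\pi(A)=O(\lambda^{1/(n+1)})$. Indeed, put $\Lambda=\lambda^{-1/(n+1)}$. At most $m/\Lambda$ vertices have $v_i>\Lambda/m$, and the tuples containing one of them have mass at most $n/\Lambda$. Every other tuple has mass at most $(\Lambda/m)^n/\alpha$.

Let $\cH$ be the set of tuples $\sigma$ with distinct entries and $x\in f(\sigma)$. Apply Lemma~\ref{lem:reg} with a small $\delta\le\eta^2$, and let $\cB$ be the set of $\delta$-regular boxes of density at least $\sqrt\delta$. Then condition (b) of Lemma~\ref{lem:count} holds. At most $(\delta+\sqrt\delta+n^2/m)m^n$ tuples in the support of $\pi$ lie outside $\cH\cap\bigcup\cB$, so condition (a) holds if $\delta$ is small and $r$ is large.

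Since $|\cB|$ is bounded independently of $r$, we have $0\le j:=k'-r\le4\eta r+1$ for large $r$. Each matching provided by Lemma~\ref{lem:count} contains a family of $r$ faces. Each such family lies in at most
\[ m^{nj}/j!\le k^{dj}\exp\big(O(\eta r\log\tfrac1\eta)\big) \]
matchings of size $k'$. So the logarithm of the number of families is at least $dr\log(k/e)-O(\eta r\log\frac1\eta)$ for large~$r$. This exceeds $d\log r!-\varepsilon r$ if $\eta$ is small enough.
\end{proof}

\section{Tverberg partitions in the plane}

In the plane, Lemma~\ref{lem:birch} allows us to complete the matchings to partitions without additional points. Call $X\subset\R^2$ \emph{generic} if no three of its points are collinear and no three lines spanned by disjoint pairs are concurrent. A partition that is not a Tverberg partition remains so after a small perturbation of the points. So it suffices to prove lower bounds for generic sets, and Theorem~\ref{thm:main}(a) is the case $\kappa=2/9$ of the next result.

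\begin{thm}\label{thm:plane}
Let $X$ be a generic set of $N=3r-2$ points in $\R^2$ that satisfies the hypothesis of Lemma~\ref{lem:frac} with $\alpha=1/5$ and some $\kappa\ge2/9$. Then $X$ has at least
\[ (9\kappa/2)^{N/3}\exp\big(-O(N^{12/13}\log N)\big)\cdot((r-1)!)^2 \]
Tverberg partitions into $r$ parts.
\end{thm}

\begin{proof}
We may assume that $N$ is large. Take $x$, $v$, $\pi$ from Lemma~\ref{lem:frac}. The convex hulls of the triples in the support of $\pi$ intersect in a nonempty convex polygon, possibly degenerate, and we replace $x$ by one of its vertices. Then $x$ is a point of $X$ or the crossing of two segments with four distinct endpoints in~$X$. A closed halfplane containing $x$ meets every triple in the support of $\pi$. As the marginals are uniform, it contains at least $N/3$, and hence at least $r$, points of~$X$.

Delete $x$ or the four endpoints, respectively. We are left with a set $X'$ of $3k_0$ points, where $k_0=r-1$ or $k_0=r-2$. Each partition of $X'$ into triangles containing $x$ gives a different Tverberg partition of $X$, so we count those.

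From now on, halfplanes are bounded by lines through $x$ that miss~$X'$. Such a halfplane $h$ contains at least $k_0$ points of $X'$, so its \emph{slack} $s(h)=|h\cap X'|-k_0$ lies between $0$ and $k_0$. A triangle of $X'$ that contains $x$ has one or two vertices in $h$. In the second case we call it \emph{double} for~$h$. By Lemma~\ref{lem:birch}, a matching $\cM$ of triangles of $X'$ containing $x$ extends to a partition of $X'$ into such triangles if
\begin{equation}\label{eq:slack}
\text{for every $h$, at most $s(h)$ triangles of $\cM$ are double for $h$.}
\end{equation}
A $\pi$-random triple lies in $X'$ with probability at least $1-12/N$. Its expected number of entries in $h\cap X'$ is at most $1+s(h)/k_0$. With $k=N/3$ we conclude that
\begin{equation}\label{eq:double}
k\cdot\pi(\text{double for }h)\le k\big(s(h)/k_0+12/N\big)\le s(h)+6 .
\end{equation}

Let $a=\lfloor N^{1/13}\rfloor$. Cut the plane by $a^4$ lines through $x$ into \emph{fine} double wedges, each containing at most $2N/a^4$ points of~$X'$. Group these into $a^2$ \emph{coarse} double wedges, each made of $a^2$ consecutive fine ones. Call a halfplane \emph{tight} if it is bounded by one of the $a^4$ lines and has slack at most $N/a^3$. Partition $X$ into $X\setminus X'$ and the subsets of $X'$ in the $2a^4$ single wedges.

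Let $\cH$ be the set of triples of $X'$ that contain $x$ in their convex hull, have their vertices in three different coarse double wedges, and are not double for any tight halfplane. These properties depend only on the single wedges containing the vertices. So $\cH$ is the union of a set $\cB$ of boxes, with $|\cB|\le8a^{12}=O(N/a)$.

We claim that $\pi(\cH)\ge1-O(1/a)$. At most $a$ coarse double wedges have $v$-weight above $1/a$, and the triples meeting one of them have mass at most $6/a$. By Lemma~\ref{lem:frac}(b), the triples with two entries in one of the other coarse double wedges have mass at most $15/a$.

Next, rotate a halfplane through a coarse double wedge; there are two choices of side. If a triangle has at most one vertex in this double wedge, then its number of vertices in the halfplane changes at most once. So if it is double for a tight halfplane encountered during the rotation, then it is double for the first or the last tight one. Altogether there are at most $4a^2$ such first and last halfplanes. By~\eqref{eq:double} the triples that are double for one of them have mass $O(a^2\cdot a^{-3})$. This proves the claim.

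Apply Lemma~\ref{lem:count} with $\eta=C_0/a$, where $C_0\ge5$ is a large absolute constant. Every matching $\cM$ it provides satisfies~\eqref{eq:slack}. To see this, let the boundary of $h$ lie in a fine double wedge with $b\le2N/a^4$ points, and let $h'$ and $h''$ be obtained by rotating $h$ to its two boundary lines. A triangle of $\cM$ that is double for $h$ is double for $h'$ or $h''$. If both are tight, there is no such triangle. Otherwise, say $s(h')>N/a^3$. By~\eqref{eq:double} and the definition of the $k_t$, the number of triangles of $\cM$ that are double for $h$ is at most
\[ (1-\eta)(s(h')+6)+b\le s(h')-C_0N/a^4+6+b\le s(h')-b\le s(h). \]

Thus every $\cM$ extends to a partition. We have $k_0-k'=O(N/a)$, so each partition contains at most $\binom{k_0}{k'}\le N^{O(N/a)}$ of the matchings. The logarithm of the number of partitions is therefore at least
\[ 2k\log\frac ke+k\log\frac{9\kappa}2-O\Big(\frac Na\log N\Big). \]
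Since $2k\log(k/e)=2\log(r-1)!+O(\log N)$, this finishes the proof.
\end{proof}

\section{Planar sets with a deep point}

Every planar set $X$ admits a point of depth at least $|X|/3$, and in Sierksma's example no point is much deeper. We show that for large $r$ only sets of this kind can violate the planar conjecture.

\begin{thm}\label{thm:deep}
For every $\varepsilon>0$ there is a $c>0$ such that the following holds for all large~$r$. If $X$ is a set of $3r-2$ points in $\R^2$, no three collinear, and some point of the plane has depth at least $(\frac13+\varepsilon)|X|$, then $X$ has at least $(1+c)^r((r-1)!)^2$ Tverberg partitions into $r$ parts.
\end{thm}

\begin{proof}
A small perturbation lowers the depth of a point by at most two. After halving $\varepsilon$ we may thus assume that $X$ is generic. Let $N=|X|$, let $z$ be the deep point, and fix $\eta\in(0,\frac1{100}]$ small in terms of~$\varepsilon$. By Theorem~\ref{thm:plane} it suffices to verify~\eqref{eq:hyp} with $\alpha=1/5$ and $\kappa=2/9+\eta$.

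Let $\rho$ be so small that no line meets three of the disks of radius $\rho$ around the points of~$X$. Let $v\colon\R^2\to W_N$ be continuous, and let $\mu_x$ spread the mass $v_i(x)$ uniformly over the $i$th disk. Let $\tri(x)$ be the probability that three independent $\mu_x$-random points span a triangle containing~$x$. Then $Z_\rho(x,v(x))\ge\tri(x)$, so we may assume that $\tri(x)<2/9+\eta$ for all~$x$.

For a ray $R$ from $x$, let $\cro_x(R)$ be the probability that the segment between two independent $\mu_x$-random points meets~$R$. Call $R$ \emph{sparse} if $\cro_x(R)<2/9+\eta$; this is an open condition on $x$ and the direction of~$R$. Up to null sets, a triangle $pqs$ contains $x$ exactly if $qs$ meets the ray from $x$ pointing away from~$p$. So $\tri(x)$ is an average of values $\cro_x(R)$, and every $x$ has a sparse ray.

If two sparse rays bound a wedge of mass $b\le1/2$, then $2b(1-b)<4/9+2\eta$, since a segment leaving the wedge meets one of them. Hence $b<1/3+6\eta$. We claim that some $x$ has three sparse rays that cut the plane into wedges of mass less than $1/3+6\eta$ each.

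Suppose not. For $\theta\in[0,2\pi]$ let $\psi_x(\theta)$ be the $\mu_x$-mass of the wedge at $x$ from direction $0$ to direction~$\theta$. By Carath\'eodory's theorem and the preceding bound, the origin is not a convex combination of points $\exp(2\pi i\,\psi_x(\theta))$ with $\theta$ sparse at~$x$. Choose sparse directions locally and combine these points with a partition of unity. This gives a nowhere zero continuous map $\R^2\to\C$. On a large circle the outward ray is sparse, so there the map is homotopic in $\C\setminus\{0\}$ to $x\mapsto\exp(2\pi i\,\psi_x(\arg x))$. The latter has degree one, a contradiction.

Fix such a point $x$, with rays $R_1,R_2,R_3$ and with wedges $V_1,V_2,V_3$ in cyclic order. Their masses $b_1,b_2,b_3$ are within $12\eta$ of $1/3$. Call a segment \emph{long} if it meets two of the rays, and let $\lambda$ be the probability of this event. Then
\[ \tfrac23+3\eta>\sum_j\cro_x(R_j)\ge1-\sum_jb_j^2+\lambda\ge\tfrac23-5\eta+\lambda, \]
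so $\lambda<8\eta$. A triangle with one vertex in each wedge and no long side contains~$x$. Therefore
\begin{equation}\label{eq:tri}
\tri(x)\ge6b_1b_2b_3-24\eta=\tfrac29-O(\eta).
\end{equation}

Let $C_j$ be the closed wedge obtained from $V_j\cup V_{j+1}$, with indices modulo~$3$, by trimming a wedge of mass $3\sqrt\eta$ from each of its two ends. If $C_j$ had angle greater than $\pi$, then all segments between the two trimmed pieces would be long, which would give $\lambda\ge18\eta$. So the $C_j$ are convex, and they have only $x$ in common. Hence there is a closed halfplane containing $z$ whose interior misses some~$C_j$. Its $\mu_x$-mass is at most $1/3+7\sqrt\eta$.

This halfplane contains at least $(\frac13+\varepsilon)N-2$ of the disks entirely. For small $\eta$ and large $N$, the vector $v(x)$ thus has total variation distance at least $\varepsilon/2$ from the uniform distribution. Pinsker's inequality gives $N^3\prod_iv_i(x)^{3/N}\le e^{-3\varepsilon^2/2}$. Together with~\eqref{eq:tri} this yields~\eqref{eq:hyp} if $\eta$ is small enough.
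\end{proof}

\begin{rem}
For $\eta=0$ the three wedges in this proof cannot exist. The argument with rays then proves Theorem~\ref{thm:select} for generic planar sets and small $\rho$. So Theorem~\ref{thm:main}(a) and Theorem~\ref{thm:deep} do not depend on algebraic geometry. For $d\ge3$, Lemma~\ref{lem:frac} still gives a fractional partition with no additional points. What is missing there is a substitute for Lemma~\ref{lem:birch} that completes almost perfect matchings.
\end{rem}

\end{document}
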